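\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[headings]{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{defiABC}[thmABC]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{subsection}

\newcommand{\bA}{\mathbb A}
\newcommand{\bD}{\mathbb D}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\an}{\mathrm{an}}
\newcommand{\perf}{\mathrm{perf}}
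\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\FEt}{\mathbf{F\acute{E}t}}
\newcommand{\la}{\longrightarrow}
\newcommand{\ov}{\overline}
\newcommand{\hotimes}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Purity and Riemann existence in positive characteristic]{Purity and Riemann existence for rigid spaces\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}
\noindent{\small{\bf Abstract} --- We prove Zariski--Nagata purity for smooth rigid spaces over a non-archimedean field $K$ of characteristic $p>0$. More generally, we show that generically \'etale finite covers of a normal, generically smooth rigid space extend across analytic subsets of codimension at least two. If $K$ is algebraically closed, then a finite \'etale cover extends across a divisor as soon as it does so along every disc, and a finite \'etale cover of the analytification of a variety is algebraic as soon as it is algebraic on every curve. No restriction is placed on wild ramification. The proofs rest on a growth condition for Hasse derivatives, and on a splitting of Frobenius which turns this condition into a supply of bounded functions.}
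\end{quotation}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

Finite \'etale covers of rigid-analytic spaces in characteristic $p>0$ can have essential singularities. For example, let $f$ be a Laurent series converging on the punctured unit disc, in which infinitely many negative exponents occur, all of them prime to $p$. Then the Artin--Schreier cover $w^p-w=f$ does not extend to a finite cover of the disc. For the same reason, the analytic affine line has finite \'etale covers which are not algebraic.

These examples leave two questions. Can such a singularity be concentrated in codimension two, say at the origin of the bidisc, or does Zariski--Nagata purity hold for rigid spaces? And is the failure of the Riemann existence theorem in higher dimension fully explained by its failure for curves? To our knowledge, neither question has been answered. In this paper, we settle both.

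Let us first recall what happens in characteristic zero. Over the complex numbers, Grauert and Remmert \cite{GR58} showed that a finite unramified cover of the complement of a nowhere dense analytic subset in a normal space always extends to a branched cover. Over a non-archimedean field of characteristic zero, the Riemann existence theorem is due to L\"utkebohmert \cite{Lut93} (see also \cite{Ram05}), and the analogue of the theorem of Grauert and Remmert was deduced from his results by Hansen \cite[Theorem~1.6]{Han20}. Purity is a consequence of this extension theorem, whose proof passes through resolution of singularities and extension across divisors. In characteristic $p$, the first of these steps is unavailable and the second is false, although covers with Galois group of order prime to $p$ still behave well, see \cite[\S6.3]{Ber93} and \cite{Lut93}. Another route to purity is to extend the direct image of the structure sheaf as a coherent sheaf. The theorems which make this possible (see \cite{Lut22}) need codimension at least three, and the same restriction appears in the purity statement used by Fargues \cite{Far20}. Already on a punctured surface, vector bundles do not extend in general.

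\subsection*{Main results}

Let $K$ be a non-archimedean field of characteristic $p>0$. By a \emph{cover} of a normal rigid space $X$ we mean a finite, generically \'etale morphism $Y\to X$ with $Y$ normal (Definition~\ref{def:cover}). Covers form a category $\Cov_X$, which contains the category $\FEt_X$ of finite \'etale morphisms. Our first result answers the question about purity.

\begin{thmABC}[see Theorem~\ref{thm:purity}]\label{thmA}
Let $X$ be a normal and generically smooth rigid space over $K$, and let $S\subseteq X$ be an analytic subset of codimension at least two. Then the restriction functor $\Cov_X\to\Cov_{X\setminus S}$ is an equivalence. If $X$ is smooth, then so is $\FEt_X\to\FEt_{X\setminus S}$.
\end{thmABC}

Along a divisor there is an obstruction to extension, and we show that it is always visible in dimension one.

\begin{thmABC}[see Theorem~\ref{thm:discs} and Corollary~\ref{cor:tame}]\label{thmB}
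Suppose that $K$ is algebraically closed. Let $X$ be a normal rigid space, let $Z\subseteq X$ be a nowhere dense analytic subset, and let $Y\to X\setminus Z$ be finite \'etale. Then $Y$ extends to a cover of $X$ if and only if for every morphism $c\colon\bD\to X$ with $c^{-1}(Z)=\{0\}$, the pull-back $c^*Y$ extends to a cover of the disc $\bD$. This is the case if $Y\to X\setminus Z$ is tame.
\end{thmABC}

For algebraic varieties we obtain the following form of the Riemann existence theorem.

\begin{thmABC}[see Corollary~\ref{cor:small-boundary} and Theorem~\ref{thm:RET}]\label{thmC}
Let $U$ be a separated scheme of finite type over $K$, and let $Y\to U^\an$ be finite \'etale. Then $Y$ is algebraic in each of the following cases.
\begin{enumerate}[(a)]
\item The scheme $U$ is the complement of a closed subset of codimension at least two in a proper, normal and generically smooth $K$-scheme.
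\item The field $K$ is algebraically closed, and the pull-back of $Y$ to every smooth algebraic curve mapping to $U$ is algebraic.
\end{enumerate}
\end{thmABC}

Case (a) applies, for instance, to the Siegel modular varieties of genus $g\geq 2$ and level $N\geq 3$ prime to $p$.

\subsection*{Proof strategy}

A cover extends as soon as it carries one bounded function which separates the points of one fibre. By Noether normalisation, it is enough to find such a function for a finite \'etale cover $Y$ of the complement of a hypersurface $\{g=0\}$ in a polydisc. These reductions are standard, and we collect them in Section~\ref{s:covers}.

If we allow $p$-power roots of functions, then approximate solutions with small growth exist on every such $Y$, whether it extends or not. The problem is to come back from the perfection to honest functions. We do this by means of a splitting of Frobenius, which can be written in terms of Hasse derivatives. Its norm is therefore controlled by the radii of the discs over which $Y$ splits. It remains to bound these radii from below by a power of $|g|$. On a single line along which $Y$ extends this is elementary, and a convexity argument spreads the bound from a small set of lines to the whole polydisc.

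\subsection*{Moderate covers}

In Section~\ref{s:moderate} we carry out this plan over an algebraically closed field. We write $|f|_t$ for the supremum of $|f|$ over the locus $|g|=e^t$, and $\partial_i^{[j]}$ for the $j$-th Hasse derivative with respect to the coordinate $x_i$.

\begin{defiABC}[see Definition~\ref{def:moderate}]
The cover $Y$ is \textbf{moderate} if there is a $k\geq1$ such that $|\partial_i^{[j]}f|_t\leq e^{jk(1-t)}|f|_t$ for all $f\in\cO(Y)$ and all $i$, $j$, $t$.
\end{defiABC}

\begin{thmABC}[see Theorem~\ref{thm:criterion}]\label{thmE}
Suppose that $g$ has Gauss norm one and is distinguished of positive degree in every variable. Then $Y$ extends to the polydisc if and only if it is moderate, if and only if it extends along a non-meagre set of lines in each coordinate direction.
\end{thmABC}

Several ingredients of the proof have well-known models. Measuring ramification by a radius of splitting goes back to \cite{Lut93} and, in another form, to Abbes and Saito \cite{AS02}. Logarithmic convexity of such radii is familiar from $p$-adic differential equations \cite{CD94}, and its combination with Baire's theorem imitates the classical extension theorems of Hartogs and Levi, see \cite{Siu74}. The approximation in the perfection (Lemma~\ref{lem:approx}) is an elementary variant of the perfectoid Riemann extension theorem of Scholze \cite{Sch15}, as used by Andr\'e \cite{And18} and made quantitative by Bhatt \cite{Bha18}.

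\subsection*{Purity and Riemann existence}

In Section~\ref{s:main} we deduce Theorems~\ref{thmA}--\ref{thmC} from Theorem~\ref{thmE}. Purity follows because a general line misses a subset of codimension two, and a separate descent argument handles arbitrary base fields. We finish with examples. One of them shows that in Theorem~\ref{thmB} it is not enough to test a single family of discs transversal to $Z$.

\section*{Notation and conventions}

\begin{itemize}[leftmargin=*]
\item Throughout, $K$ is a field of characteristic $p>0$, complete for a non-trivial non-archimedean absolute value, with valuation ring $K^\circ$. The letter $q$ denotes a power of $p$.
\item Rigid spaces are as in \cite{BGR}, and points are classical points unless we say otherwise. Analytic subsets are closed. A space is \emph{generically smooth} if its smooth locus is dense. For reduced spaces over a perfect field this is automatic.
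\item We write $T_n=K\langle x_1,\dots,x_n\rangle$, $\bD^n=\Sp(T_n)$ and $\bD=\bD^1$.
\item For a reduced affinoid algebra $B$ we set $B^\perf=\bigcup_q B^{1/q}$. If $K$ is algebraically closed, we regard elements of $B^\perf$ as $K$-valued functions on $\Sp(B)$, so that supremum norms make sense for them.
\item For a vector $b$ with entries in an $\bF_p$-algebra, $b^{(p)}$ is the vector of $p$-th powers of its entries.
\end{itemize}

\section{Covers of normal rigid spaces}\label{s:covers}

The goal of this section is to reduce the extension problem for covers to the construction of a single function on a cover of a Zariski open subset of a polydisc. We review the necessary function theory in \S\ref{ss:review} and give the reductions in \S\ref{ss:reductions}, compare \cite{Han20}.

\subsection{Review of extension theorems}\label{ss:review}

We use the following results, all of which are valid in every characteristic.

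\begin{fact}\label{fact}
Let $X$ be a rigid space over $K$.
\begin{enumerate}[(1)]
\item\label{f:norm} (\cite[\S\S1--2]{Con99}) Affinoid algebras are excellent. The normalisation of $X$ exists, is finite over $X$, and is given on affinoids by the normalisation of rings. The irreducible components of $X$ are the images of its connected components.
\item\label{f:riemann} (\cite{Bar76}, \cite[Theorem~1.6]{Lut74}) Suppose that $X$ is normal and that $Z\subseteq X$ is a nowhere dense analytic subset. Then every bounded function on $X\setminus Z$ extends uniquely to $X$. If $Z$ has codimension at least two, then every function on $X\setminus Z$ does.
\item\label{f:RS} (Remmert--Stein, \cite{Lut74}) Let $S\subseteq X$ be an analytic subset, and let $N$ be an analytic subset of $X\setminus S$ of pure dimension $d>\dim S$. Then $N$ is the restriction of an analytic subset of $X$ of pure dimension $d$.
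\item\label{f:sup} (\cite[\S6.2]{BGR}) On a reduced affinoid algebra, the supremum norm is complete and defines the topology. Homomorphisms of affinoid $K$-algebras do not increase it.
\end{enumerate}
\end{fact}

Applying \ref{f:riemann} to idempotents on the normalisation, we see that a non-empty Zariski open subset of an irreducible rigid space is irreducible.

\subsection{Extension of covers}\label{ss:reductions}

\begin{defi}\label{def:cover}
Let $X$ be a normal rigid space. A \textbf{cover} of $X$ is a finite morphism $\pi\colon Y\to X$ with $Y$ normal, for which there is a nowhere dense analytic subset $Z\subseteq X$ such that $\pi^{-1}(Z)$ is nowhere dense and $\pi$ is \'etale over $X\setminus Z$. A cover of a dense Zariski open subset $U\subseteq X$ \textbf{extends to $X$} if it is isomorphic to the restriction of a cover of $X$.
\end{defi}

If a cover $Y\to U$ is the restriction of any finite morphism $Y_1\to X$, then it extends: take the normalisation of the union of the irreducible components of $Y_1$ which meet $Y$.

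\begin{lem}\label{lem:ff}
Let $X$ be normal and let $U\subseteq X$ be a dense Zariski open subset. Then the functor $\Cov_X\to\Cov_U$ is fully faithful. Moreover, a cover $Y\to U$ extends to $X$ if it extends to every member of an admissible open covering of $X$, or if its restriction to a smaller dense Zariski open subset extends to $X$.
\end{lem}

\begin{proof}
For the first assertion we may assume that $X$ is affinoid. By Fact~\ref{fact}~\ref{f:riemann}, the algebra of a cover of $X$ is the algebra of bounded functions on its restriction to $U$, and full faithfulness follows. Consequently, local extensions are unique up to unique isomorphism, and hence they glue. For the last assertion, apply full faithfulness with $U$ in place of $X$.
\end{proof}

Let $Y\to U$ be a cover of a connected normal space and let $h\in\cO(Y)$. The characteristic polynomial of $h$ is defined over the locus where $Y$ is \'etale. Its coefficients are symmetric functions of the values of $h$, so they extend to $U$ by Fact~\ref{fact}~\ref{f:riemann}.

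\begin{lem}\label{lem:one-function}
Let $U\subseteq\bD^n$ be a dense Zariski open subset and let $Y\to U$ be a cover. Suppose that there is an $h\in\cO(Y)$ whose characteristic polynomial $P$ has coefficients in $T_n$ and non-zero discriminant. Then $Y$ extends to $\bD^n$.
\end{lem}

\begin{proof}
The algebra $T_n[w]/(P)$ is finite, free and generically \'etale over $T_n$, so its normalisation defines a cover $\ov Y$ of $\bD^n$. Over the dense Zariski open subset of $U$ where $Y$ is \'etale and the discriminant does not vanish, the function $h$ identifies $Y$ with $\ov Y$. We conclude by Lemma~\ref{lem:ff}.
\end{proof}

\begin{lem}\label{lem:noether}
Let $X=\Sp(A)$ be a connected, normal and generically smooth affinoid of dimension $n$.
\begin{enumerate}[(1)]
\item There exists a cover $\nu\colon X\to\bD^n$.
\item Let $Y\to U$ be a cover of a dense Zariski open $U\subseteq X$, and let $U'\subseteq\bD^n$ be a dense Zariski open subset with $\nu^{-1}(U')\subseteq U$. If the composition $Y|_{\nu^{-1}(U')}\to U'$ extends to $\bD^n$, then $Y$ extends to $X$.
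\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose a finite injective homomorphism $T_n\to A$, $x_i\mapsto a_i$. Choose $s_1,\dots,s_n\in A$ of supremum norm less than one whose differentials form a basis of $\Omega^1_X$ at some smooth point. The homomorphism $x_i\mapsto a_i^p+s_i$ has the same reduction as the finite homomorphism $x_i\mapsto a_i^p$, so it is finite by \cite[6.3.5, Theorem~1]{BGR}. It is \'etale at the chosen point, and hence defines a cover because $X$ is irreducible.

(2) Let $\ov Y\to\bD^n$ be the extension. By Lemma~\ref{lem:ff}, the given morphism to $X$ over $U'$ extends to a morphism $\ov Y\to X$ over $\bD^n$. This is a cover of $X$ which agrees with $Y$ over $\nu^{-1}(U')$, and we apply Lemma~\ref{lem:ff} once more.
\end{proof}

\section{Moderate covers}\label{s:moderate}

In this section, $K$ is algebraically closed. We introduce moderate covers in \S\ref{ss:hasse}, and show in \S\ref{ss:lines} that moderation can be tested on lines. After two lemmas on the perfection in \S\ref{ss:perf}, we prove in \S\ref{ss:criterion} that moderate covers extend.

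\subsection{Hasse derivatives}\label{ss:hasse}

Recall that $g\in T_n$ of Gauss norm one is \textbf{distinguished} of degree $m$ in $x_i$ if its reduction is, up to a non-zero constant, a monic polynomial of degree $m$ in $x_i$.

\begin{setup}\label{setup}
We fix the following data and notation:
\begin{itemize}
\item $n\geq1$, and $g\in T_n$ has Gauss norm one and is distinguished of positive degree in every variable,
\item $U=\{g\neq0\}\subseteq\bD^n$, and $Y\to U$ is finite \'etale,
\item $\Lambda=\{\log|c| : 0\neq c\in K^\circ\}$, a dense subset of $(-\infty,0]$ stable under multiplication by positive rational numbers,
\item for $t\in\Lambda$, we set $U_t=\{|g|=e^t\}$ and $U_{\geq t}=\{|g|\geq e^t\}$, and we denote their preimages in $Y$ by $Y_t$ and $Y_{\geq t}$,
\item $|f|_t$ is the supremum norm of a function $f$ on $Y_t$ or on $U_t$.
\end{itemize}
\end{setup}

The condition on $g$ is harmless. Given any non-zero $g_0\in T_n$, let $g$ be a scalar multiple of $x_1g_0$ of Gauss norm one, and let $m\geq1$ be the total degree of its reduction. After a general change of coordinates in $\mathrm{GL}_n(K^\circ)$, every $x_i^m$ occurs in this reduction, so that $g$ is as required.

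The spaces $Y_t$ and $Y_{\geq t}$ are reduced affinoids. Since $T_n[1/g]$ is dense in every $\cO(U_{\geq t})$, the restriction maps between the algebras $\cO(Y_{\geq t})$ have dense image. Thus $Y$ is quasi-Stein, and $\cO(Y)$ is dense in every $\cO(Y_{\geq t})$, see \cite{Kie67}. Moreover, we have $|g(a)-g(a')|\leq\max_i|a_i-a_i'|$ for $a,a'\in\bD^n$, and therefore
\begin{equation}\label{eq:ball}
\text{the open polydisc of radius $e^t$ around a point of $U_t$ is contained in $U_t$.}
\end{equation}

Since $Y\to U$ is \'etale, the Taylor homomorphism $f(x)\mapsto f(x+T)$ lifts uniquely to a homomorphism of sheaves of rings
\[
\cO_Y\la\cO_Y[\![T_1,\dots,T_n]\!],\qquad f\mapsto\sum_I\partial^{[I]}f\cdot T^I,
\]
which is the identity modulo $(T_1,\dots,T_n)$. (Here and below, $T=(T_1,\dots,T_n)$ inside a power series denotes formal variables.) For $y\in Y$, the series $f_y=\sum_I(\partial^{[I]}f)(y)\,T^I$ is the expansion of $f$ at $y$ in the local coordinates $T=x-x(y)$. We have $\partial^{[I]}=\partial_1^{[I_1]}\cdots\partial_n^{[I_n]}$, and $\partial_i^{[j]}$ commutes with restriction to lines parallel to the $i$-th axis.

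\begin{defi}\label{def:moderate}
We say that $Y$ is \textbf{moderate in direction $i$} if there is an integer $k\geq1$ with
\[
|\partial_i^{[j]}f|_t\leq e^{jk(1-t)}|f|_t\qquad\text{for all }f\in\cO(Y),\ j\geq0,\ t\in\Lambda.
\]
We say that $Y$ is \textbf{moderate} if it is moderate in every direction.
\end{defi}

Estimates of this kind come from the following observation. If $B$ is a finite \'etale algebra over an $\bF_p$-algebra $A$, then the relative Frobenius of $B$ over $A$ is an isomorphism. Hence for every column vector $b$ whose entries generate the $A$-module $B$, there is a matrix $M$ over $A$ with $b=Mb^{(p)}$.

\begin{lem}\label{lem:frobenius}
Let $t\in\Lambda$, and let $b$ be a vector of generators of the $\cO(U_t)$-module $\cO(Y_t)$, each of supremum norm at most one. Suppose that $b=Mb^{(p)}$ for a matrix $M$ over $\cO(U_t)$ whose entries have supremum norm at most $\mu$, where $\mu\geq1$. Then
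\[
|\partial^{[I]}f|_t\leq(\mu^2e^{-t})^{|I|}\,|f|_t\qquad\text{for all }f\in\cO(Y_t)\text{ and all }I.
\]
\end{lem}

\begin{proof}
Fix $y\in Y_t$ with image $a\in U_t$, and set $r=e^t\mu^{-2}$. By the size of a term $cT^I$ we mean $|c|r^{|I|}$. Let $M_a$ be the expansion of $M$ at $a$. By \eqref{eq:ball} and Cauchy's estimate, the coefficients of $T^I$ in $M_a$ are bounded by $\mu e^{-t|I|}$. So all terms of $M_a$ have size at most $\mu$, and the non-constant ones have size at most $\mu^{-1}$. The vector $v=b_y-b(y)$ has no constant term and satisfies
\[
v=\big(M_a-M(a)\big)\,b(y)^{(p)}+M_a\,v^{(p)}.
\]
The terms of degree $l$ on the right involve only terms of $v$ of degree less than $l$. As $\mu\cdot\mu^{-p}\leq\mu^{-1}$, induction on $l$ shows that all terms of $v$ have size at most $\mu^{-1}$.

It follows that $b_y$, and hence $f_y$ for every $f\in\cO(Y_t)$, converges on the closed polydisc of any radius $r'\in|K^\times|$ with $r'<r$. Thus $f\mapsto f_y$ is a homomorphism from $\cO(Y_t)$ to the affinoid algebra of this polydisc. By Fact~\ref{fact}~\ref{f:sup} we get $|(\partial^{[I]}f)(y)|\,(r')^{|I|}\leq|f|_t$. Now let $r'$ tend to $r$.
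\end{proof}

\begin{cor}\label{cor:easy}
In Setup~\ref{setup}, the following hold.
\begin{enumerate}[(1)]
\item\label{c:fixed} For every $t\in\Lambda$ there is a constant $C_t$ with $|\partial^{[I]}f|_t\leq C_t^{|I|}|f|_t$ for all $f\in\cO(Y_t)$ and all $I$.
\item\label{c:extends} If $Y$ extends to $\bD^n$, then $Y$ is moderate.
\end{enumerate}
\end{cor}

\begin{proof}
Assertion \ref{c:fixed} is immediate from Lemma~\ref{lem:frobenius}. For \ref{c:extends}, let $\Sp(B)$ be the extension, and let $b$ be a vector of generators of the $T_n$-module $B$ of supremum norm at most one. The algebra $B[1/g]$ is \'etale over $T_n[1/g]$, so $b=g^{-N}M_0b^{(p)}$ for some $N\geq0$ and some matrix $M_0$ over $T_n$. Thus Lemma~\ref{lem:frobenius} applies for every $t$ with $\mu=Ce^{-Nt}$, where $C\geq1$ is independent of $t$.
\end{proof}

\subsection{Testing moderation on lines}\label{ss:lines}

Write $x=(x',x_n)$. The series $g-z\in K\langle x',z,x_n\rangle$ is distinguished in $x_n$. By Weierstrass division, the morphism $(x',g)\colon\bD^n\to\bD^{n-1}\times\bD$ is therefore finite and flat, and so is the induced morphism
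\begin{equation}\label{eq:flat}
Y\la\bD^{n-1}\times(\bD\setminus\{0\}).
\end{equation}
We denote the last coordinate on the target by $z$.

For $a\in\bD^{n-1}$ and $t\in\Lambda$, let $\|f\|_{a,t}$ be the supremum of $|f|$ over the points of $Y_t$ with $x'=a$. For $s\in\Lambda$, let $|f|_{s,t}$ be the supremum of $|f|$ over the points of $Y_t$ with $|x_1|,\dots,|x_{n-1}|\leq e^s$. In particular $|f|_{0,t}=|f|_t$.

\begin{lem}\label{lem:convex}
Let $f\in\cO(Y)$ and $s,t\in\Lambda$.
\begin{enumerate}[(1)]
\item\label{l:cont} The function $a\mapsto\|f\|_{a,t}$ is continuous on the metric space $(K^\circ)^{n-1}$.
\item\label{l:conv} For every rational $\lambda\in(0,1)$, we have $|f|_{\lambda s,t}\leq|f|_{s,t/\lambda}^{\lambda}\cdot|f|_0^{1-\lambda}$.
\item\label{l:lim} As $\lambda\to0$, the numbers $|f|_{\lambda s,t}$ converge to $|f|_t$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w^m+\alpha_1w^{m-1}+\dots+\alpha_m$ be the characteristic polynomial of $f$ with respect to \eqref{eq:flat}. The maximum of $|f|$ on the fibre over a point $P$ equals $\max_j|\alpha_j(P)|^{1/j}$. It is therefore enough to prove the three assertions for a function
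\[
\alpha=\sum_{l\in\bZ}c_l(x')z^l=\sum_{J,l}c_{J,l}\,(x')^Jz^l
\]
on the target of \eqref{eq:flat}. We have $\|\alpha\|_{a,t}=\max_l|c_l(a)|e^{lt}$, which is a Lipschitz function of $a$. This gives \ref{l:cont}. Assertions \ref{l:conv} and \ref{l:lim} follow from the formula $|\alpha|_{s,t}=\max_{J,l}|c_{J,l}|e^{s|J|+lt}$.
\end{proof}

A \textbf{line in direction $i$} is a fibre $L$ of the projection $\bD^n\to\bD^{n-1}$ which forgets $x_i$. These lines are parametrised by the complete metric space $(K^\circ)^{n-1}$. We say that $Y$ \textbf{extends along $L$} if $Y|_{L\cap U}$ extends to $L$. Note that $L$, $g|_L$ and $Y|_{L\cap U}$ satisfy Setup~\ref{setup} with $n=1$.

\begin{prop}\label{prop:lines}
If $Y$ extends along a non-meagre set of lines in direction $i$, then $Y$ is moderate in direction $i$.
\end{prop}

\begin{proof}
By Corollary~\ref{cor:easy} we may assume that $n\geq2$, and by symmetry that $i=n$. We abbreviate $\partial_n^{[j]}$ to $\partial^{[j]}$.

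\emph{Step 1: a small polydisc of lines.} For $k\geq1$, let $E_k$ be the set of all $a\in(K^\circ)^{n-1}$ such that
\[
\|\partial^{[j]}f\|_{a,t}\leq e^{jk(1-t)}\|f\|_{a,t}\qquad\text{for all }f\in\cO(Y),\ j\geq0,\ t\in\Lambda.
\]
These sets are closed by Lemma~\ref{lem:convex}~\ref{l:cont}. By Corollary~\ref{cor:easy}~\ref{c:extends}, their union contains every line along which $Y$ extends. Hence some $E_k$ has non-empty interior. After a translation, $E_k$ contains the polydisc of radius $e^s$ around the origin, for some $s\in\Lambda$. Enlarging $k$, we may also assume that $e^k\geq C_0$, where $C_0$ is the constant of Corollary~\ref{cor:easy}~\ref{c:fixed}. For all $f$, $j$ and $t$, we then have
\[
|\partial^{[j]}f|_{s,t}\leq e^{jk(1-t)}|f|_{s,t}\qquad\text{and}\qquad|\partial^{[j]}f|_0\leq e^{jk}|f|_0.
\]

\emph{Step 2: interpolation.} Fix $t\in\Lambda$ and a rational $\lambda\in(0,1)$. We apply Lemma~\ref{lem:convex}~\ref{l:conv} to $\partial^{[j]}f$. Since $\lambda(1-t/\lambda)+(1-\lambda)=1-t$, Step~1 gives
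\begin{equation}\label{eq:interpolated}
|\partial^{[j]}f|_{\lambda s,t}\leq e^{jk(1-t)}\,|f|_{s,t/\lambda}^\lambda\,|f|_0^{1-\lambda}\leq e^{jk(1-t)}\sup_{Y_{\geq t/\lambda}}|f|.
\end{equation}
The rate of growth in $j$ is the one we want, but the supremum on the right is taken over a set which is too large.

\emph{Step 3: improving the constant.} Let $y\in Y_t$ be a point with $|x_1(y)|,\dots,|x_{n-1}(y)|\leq e^{\lambda s}$. Let $r\in|K^\times|$ satisfy $r<e^{-k(1-t)}$, and let $D$ be the closed disc of radius $r$ with coordinate $\xi$. By \eqref{eq:interpolated}, the formula $f\mapsto\sum_j(\partial^{[j]}f)(y)\,\xi^j$ defines a $K$-algebra homomorphism $\cO(Y)\to\cO(D)$ which is bounded for the supremum norm on $Y_{\geq t/\lambda}$. By density it extends to $\cO(Y_{\geq t/\lambda})$, and so it comes from a morphism $\sigma\colon D\to Y$. This morphism lies over the map $\xi\mapsto(x'(y),x_n(y)+\xi)$. As $r<e^t$, it follows from \eqref{eq:ball} that $\sigma$ takes values in $Y_t$, and $x'$ is constant on its image. Consequently
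\[
|(\partial^{[j]}f)(y)|\,r^j\leq\sup_D|\sigma^*f|\leq|f|_{\lambda s,t}.
\]
Letting $r$ tend to $e^{-k(1-t)}$ and varying $y$, we obtain
\[
|\partial^{[j]}f|_{\lambda s,t}\leq e^{jk(1-t)}|f|_{\lambda s,t}.
\]
The integer $k$ does not depend on $\lambda$. We let $\lambda\to0$ and conclude by Lemma~\ref{lem:convex}~\ref{l:lim}.
\end{proof}

\subsection{Functions on the perfection}\label{ss:perf}

The first lemma of this subsection holds for every $Y$. It allows us to continue a function towards the hypersurface, with a small error and with slow growth, provided that we may extract $p$-power roots.

\begin{lem}\label{lem:approx}
Let $t'<t$ be elements of $\Lambda$, let $\gamma\in\bZ[1/p]$ be positive, and let $\theta>1$. For every $u\in\cO(Y_{\geq t})^\perf$ there exists a $u'\in\cO(Y_{\geq t'})^\perf$ such that, for $\tau\in\Lambda$,
\begin{align*}
|u'|_\tau&\leq\theta\,|u|_0\,e^{-\gamma\tau}&&\text{if }\tau\geq t',\\
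|u'-u|_\tau&\leq\theta\,|u|_t\,e^{\gamma(t-\tau)}&&\text{if }\tau\geq t.
\end{align*}
\end{lem}

\begin{proof}
By \eqref{eq:flat}, the algebra $B=\cO(Y_{\geq t'})$ is a finite projective module over the algebra $R$ of $\bD^{n-1}\times\{e^{t'}\leq|z|\leq1\}$. Choose finitely many $b_j\in B$ and $R$-linear maps $\ell_j\colon B\to R$ with $f=\sum_j\ell_j(f)b_j$ for all $f\in B$. By base change, the $\ell_j$ and this identity extend to functions on $Y_{\geq t}$, on $Y_t$ and on $Y_0$. Linear maps between finite modules over an affinoid algebra are bounded. By Fact~\ref{fact}~\ref{f:sup}, there is thus a constant $C\geq1$ which bounds the supremum norms of the $b_j$ and satisfies
\[
|\ell_j(f)|_0\leq C|f|_0\qquad\text{and}\qquad|\ell_j(f)|_t\leq C|f|_t
\]
for all $f\in\cO(Y_{\geq t})$.

Choose $q$ so large that $u^q\in\cO(Y_{\geq t})$, that $\gamma q\in\bZ$, and that $C^{2/q}\leq\theta$. Expand $\ell_j(u^q)=\sum_{l\in\bZ}c_{jl}(x')z^l$. The Gauss norms of the coefficients satisfy
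\[
|c_{jl}|\leq C|u|_0^q\qquad\text{and}\qquad|c_{jl}|\,e^{lt}\leq C|u|_t^q.
\]
The truncated series $\sum_{l\geq-\gamma q}c_{jl}z^l$ converge for $0<|z|\leq1$, so we may define $u'\in B^\perf$ by
\[
(u')^q=\sum_jb_j\sum_{l\geq-\gamma q}c_{jl}z^l.
\]
For $l\geq-\gamma q$ and $\tau\leq0$ we have $e^{l\tau}\leq e^{-\gamma q\tau}$. Hence $|u'|_\tau^q\leq C^2|u|_0^q\,e^{-\gamma q\tau}$. Next, $(u-u')^q$ is given by the same formula with the sum taken over $l<-\gamma q$. For such $l$ and for $\tau\geq t$ we have $e^{l(\tau-t)}\leq e^{\gamma q(t-\tau)}$. Hence $|u-u'|_\tau^q\leq C^2|u|_t^q\,e^{\gamma q(t-\tau)}$. It remains to take $q$-th roots.
\end{proof}

The second lemma takes us back from the perfection. This is the only place where moderation is used.

\begin{lem}\label{lem:psi}
Suppose that $Y$ is moderate, with the constant $k$ in every direction, and that $|g(0)|=1$. Then there are additive maps
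\[
\psi\colon\cO(Y_{\geq t})^\perf\la\cO(Y_{\geq t})\qquad(t\in\Lambda),
\]
compatible with restriction, such that
\begin{enumerate}[(i)]
\item $\psi(u)(y)=u(y)$ for every point $y\in Y$ above the origin,
\item $|\psi(u)|_\tau\leq e^{nk(1-\tau)}|u|_\tau$ for all $\tau\in\Lambda$ with $\tau\geq t$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A=\cO(U_{\geq t})$ and $B=\cO(Y_{\geq t})$. We first check that the monomials $x^I$ with $0\leq I_i<q$ generate $B$ as a module over the subring $B^q$ of $q$-th powers. The corresponding statement for Tate algebras holds because $K$ is perfect. We have $A=T_n\langle w\rangle/(gw-c)$ with $|c|=e^t$, and $w^l=w^q(g/c)^{q-l}$ for $0\leq l<q$, so it holds for $A$. It then holds for $B$, which is \'etale over $A$.

Thus every $u\in B^{1/q}$ can be written as $u=\sum_Ic_Ix^{I/q}$ with $c_I\in B$ and $0\leq I_i<q$. We set $\psi(u)=c_0$. To see that this is well defined, let $Q=(q-1,\dots,q-1)$. The operator $\partial^{[Q]}$ is $B^q$-linear, and
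\[
\partial^{[Q]}(x^{Q+I})=\prod_i\binom{q-1+I_i}{q-1}\cdot x^I.
\]
By Lucas' theorem, the $i$-th binomial coefficient is divisible by $p$ if $0<I_i<q$. Therefore
\begin{equation}\label{eq:psi}
c_0^q=\partial^{[Q]}(x^Qu^q).
\end{equation}
Since $B$ is reduced, $c_0$ is determined by $u$ and $q$. An expression of $u$ for $q$ is also one for $pq$, so $c_0$ is independent of $q$. Additivity, compatibility with restriction and (i) are now clear.

Applying Definition~\ref{def:moderate} in each direction in turn, we get
\[
|\partial^{[Q]}f|_\tau\leq e^{n(q-1)k(1-\tau)}|f|_\tau
\]
for $f\in\cO(Y)$. By density and Corollary~\ref{cor:easy}~\ref{c:fixed}, this holds for all $f\in B$ when $\tau\geq t$. Together with \eqref{eq:psi} and $|x^Q|_\tau\leq1$, it gives (ii).
\end{proof}

\subsection{The extension criterion}\label{ss:criterion}

We can now prove the main result of this section.

\begin{thm}\label{thm:criterion}
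In Setup~\ref{setup}, the following are equivalent:
\begin{enumerate}[(a)]
\item\label{t:ext} $Y$ extends to $\bD^n$,
\item\label{t:lines} for every $i$, the cover $Y$ extends along a non-meagre set of lines in direction $i$,
\item\label{t:mod} $Y$ is moderate.
\end{enumerate}
\end{thm}

\begin{proof}
If \ref{t:ext} holds, then $Y$ extends along every line, and \ref{t:lines} follows from Baire's theorem. Proposition~\ref{prop:lines} shows that \ref{t:lines} implies \ref{t:mod}.

Assume \ref{t:mod}, with the constant $k$ in every direction. After a translation we have $|g(0)|=1$. Let $y_1,\dots,y_d$ be the points of $Y$ above the origin. For $m\geq0$ set $\gamma_m=1-p^{-m}$, and choose a strictly decreasing sequence $t_m\to-\infty$ in $\Lambda$ such that
\[
2e^{(\gamma_{m+1}-\gamma_m)t_m}\leq2^{-m-1}.
\]
We construct elements $u_m\in\cO(Y_{\geq t_m})^\perf$ and real numbers $0<\kappa_m<2$ such that, for all $\tau\geq t_m$ in $\Lambda$,
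\begin{equation}\label{eq:iteration}
|u_m|_\tau\leq\kappa_me^{-\gamma_m\tau}\qquad\text{and}\qquad|u_{m+1}-u_m|_\tau\leq2^{-m-1}e^{-\tau}.
\end{equation}
To start, choose $f\in\cO(Y_{\geq t_0})$ whose values at $y_1,\dots,y_d$ are pairwise distinct elements of $\ov\bF_p\subseteq K$. For $q$ large enough, $u_0=f^{1/q}$ has supremum norm less than $2$, and its values at the $y_i$ have mutual distance one. Given $u_m$, pick $\theta>1$ with $\kappa_{m+1}=\theta\kappa_m<2$. Let $u_{m+1}$ be the element provided by Lemma~\ref{lem:approx} for $t=t_m$, $t'=t_{m+1}$ and $\gamma=\gamma_{m+1}$. It satisfies the first inequality in \eqref{eq:iteration} with $m+1$ in place of $m$. For $\tau\geq t_m$ we have
\[
|u_{m+1}-u_m|_\tau\leq\theta\kappa_m\,e^{-\gamma_mt_m}e^{\gamma_{m+1}(t_m-\tau)}\leq2e^{(\gamma_{m+1}-\gamma_m)t_m}e^{-\tau},
\]
which gives the second.

By \eqref{eq:iteration} and Lemma~\ref{lem:psi}~(ii), for every $t$ the functions $\psi(u_m)$ with $t_m\leq t$ form a Cauchy sequence in $\cO(Y_{\geq t})$. The limits define a function $h\in\cO(Y)$ with
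\[
|h|_\tau\leq2e^{nk}e^{-(nk+1)\tau}\qquad\text{for all }\tau\in\Lambda.
\]
So $g^{nk+1}h$ is bounded on $Y$, and by Fact~\ref{fact}~\ref{f:riemann} its characteristic polynomial has coefficients in $T_n$. By Lemma~\ref{lem:psi}~(i) and \eqref{eq:iteration} with $\tau=0$, we have $|h(y_i)-u_0(y_i)|\leq1/2$. Hence the values $h(y_i)$ are pairwise distinct, and the discriminant of this polynomial does not vanish at the origin. Now \ref{t:ext} follows from Lemma~\ref{lem:one-function}.
\end{proof}

\section{Purity and Riemann existence}\label{s:main}

In this section, we derive the theorems stated in the introduction from Theorem~\ref{thm:criterion}. We treat subsets of codimension two in \S\ref{ss:purity} and divisors in \S\ref{ss:discs}. The final \S\ref{ss:RET} contains the applications to algebraic varieties and some examples.

\subsection{Purity}\label{ss:purity}

In this subsection, $K$ need not be algebraically closed or perfect.

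\begin{thm}\label{thm:purity}
Let $X$ be a normal and generically smooth rigid space over $K$, and let $S\subseteq X$ be an analytic subset of codimension at least two. Then $\Cov_X\to\Cov_{X\setminus S}$ is an equivalence. If $X$ is smooth, then so is $\FEt_X\to\FEt_{X\setminus S}$.
\end{thm}

\begin{proof}
A cover of a smooth affinoid which is \'etale outside codimension two is \'etale, by purity for regular schemes \cite[X, Th\'eor\`eme~3.1]{SGA1}. So the second assertion follows from the first. By Lemma~\ref{lem:ff}, we have to show that every cover $\pi\colon Y\to X\setminus S$ extends, and we may assume that $X$ is a connected affinoid. By Lemma~\ref{lem:noether}, applied with $U'=\bD^n\setminus\nu(S)$, we may further assume that $X=\bD^n$ with $n\geq2$. Set $V=\bD^n\setminus S$.

\emph{Step 1: the branch locus.} The coherent sheaf $\cB=\pi_*\cO_Y$ on $V$ is reflexive, because $Y$ is normal. The trace form embeds it in its dual $\cB^\vee$, and the quotient $\cQ=\cB^\vee/\cB$ is a torsion sheaf. As $\cB$ is reflexive and $\cB^\vee$ is torsion-free, the support of every coherent subsheaf of $\cQ$ is empty or of pure codimension one. Outside the support of $\cQ$, the morphism $\pi$ is \'etale in codimension one, hence \'etale. By Fact~\ref{fact}~\ref{f:RS}, there is a non-zero $g\in T_n$ which vanishes on $S$ and on the support of $\cQ$.

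The space $\{g=0\}\setminus S$ has finitely many irreducible components, by the remark after Fact~\ref{fact}. Pick a point on each of them, and choose $N\geq1$ such that $g^N$ kills the stalks of $\cQ$ at these points. The support of $g^N\cQ$ is a union of such components and contains none of the chosen points, so it is empty. Replacing $g$ by $g^N$, we have achieved that
\begin{equation}\label{eq:codifferent}
g\cB^\vee\subseteq\cB.
\end{equation}

\emph{Step 2: algebraically closed $K$.} After replacing $g$ by a multiple and changing coordinates, the restriction of $Y$ to $\{g\neq0\}$ is as in Setup~\ref{setup}. For each $i$, the projection $\bD^n\to\bD^{n-1}$ which forgets $x_i$ is finite on $\{g=0\}$. It therefore maps $S$ onto an analytic subset of dimension at most $n-2$. Hence the lines in direction $i$ which miss $S$ form a non-empty open subset of $(K^\circ)^{n-1}$, which is non-meagre by Baire's theorem. Over such a line $Y$ is finite, so it extends along this line. By Theorem~\ref{thm:criterion} and Lemma~\ref{lem:ff}, the cover $Y$ extends to $\bD^n$.

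\emph{Step 3: arbitrary $K$.} Let $C$ be a completed algebraic closure of $K$. The sheaf of algebras $\cB_C$ on $V_C$ is torsion-free and generically \'etale. So the normalisation of $Y_C$ is a cover of $V_C$, which agrees with $Y_C$ over $\{g\neq0\}$. By Step~2 it extends to a cover $\Sp(B')$ of $\bD^n_C$. Fix a $C$-point of $\{g\neq0\}$, let $y_1,\dots,y_d\in Y(C)$ be the points above it, and choose $h\in B'$ with pairwise distinct values at these points. Since $h$ is integral, the linear form $\Tr(h\,\cdot\,)$ maps $\cB_C$ to $\cO_{V_C}$. Thus $h$ is a global section of $\cB_C^\vee$, and by \eqref{eq:codifferent} the function $gh$ is a global section of $\cB_C$.

Choose a countable admissible covering of $V$ by affinoids $V_l$. The restriction of $gh$ to $V_{l,C}$ lies in $\cB(V_l)\hotimes_KC$, and it is a convergent sum of countably many elementary tensors. Hence there is a closed $K$-subspace $E\subseteq C$ of countable type such that all these restrictions lie in the subspaces $\cB(V_l)\hotimes_KE$. The Banach space $E$ has a Schauder basis $(e_\alpha)$, see \cite[\S2.7]{BGR}. On every $V_l$ and every $V_l\cap V_{l'}$ we therefore have a unique convergent expansion $gh=\sum_\alpha h_\alpha\otimes e_\alpha$. By uniqueness, the coefficients glue to functions $h_\alpha\in\cO(Y)$.

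For $i\neq j$, some $h_\alpha$ takes different values at $y_i$ and $y_j$, because $gh$ does. As $K$ is infinite, a suitable finite $K$-linear combination $h'$ of the $h_\alpha$ takes pairwise distinct values at $y_1,\dots,y_d$. The characteristic polynomial of $h'$ has non-zero discriminant, and its coefficients lie in $\cO(V)=T_n$ by Fact~\ref{fact}~\ref{f:riemann}. We conclude by Lemma~\ref{lem:one-function}.
\end{proof}

\subsection{Extension across divisors}\label{ss:discs}

In this subsection, $K$ is algebraically closed.

\begin{thm}\label{thm:discs}
Let $X$ be a normal rigid space, let $Z\subseteq X$ be a nowhere dense analytic subset, and let $Y\to X\setminus Z$ be finite \'etale. The following are equivalent:
\begin{enumerate}[(a)]
\item $Y$ extends to $X$,
\item for every morphism $c\colon\bD\to X$ with $c^{-1}(Z)=\{0\}$ as sets, $c^*Y$ extends to $\bD$.
\end{enumerate}
\end{thm}

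\begin{proof}
The pull-back of an extension of $Y$ is finite over $\bD$, so (a) implies (b).

Assume (b). Let $c\colon W\to X$ be a morphism from a smooth affinoid curve such that $c^{-1}(Z)$ is finite. Every point of $c^{-1}(Z)$ has a neighbourhood isomorphic to $\bD$ which contains no other such point. These discs and $W\setminus c^{-1}(Z)$ form an admissible covering of $W$. By Lemma~\ref{lem:ff}, the cover $c^*Y$ extends to $W$.

To prove (a), we may assume that $X$ is a connected affinoid of dimension $n\geq1$. Let $\nu\colon X\to\bD^n$ be a cover. Choose coordinates and $g$ as in Setup~\ref{setup} such that $g$ vanishes on $\nu(Z)$ and on the branch locus of $\nu$. Then $Y'=Y|_{\nu^{-1}(U)}$ is finite \'etale over $U=\{g\neq0\}$. Let $L$ be a line in any direction, and let $W$ be the normalisation of the union of the components of $\nu^{-1}(L)$ which map onto $L$. Then $W$ is a smooth affinoid curve, finite over $L$, and equal to $\nu^{-1}(L)$ over $L\cap U$. By the previous paragraph, the pull-back of $Y$ extends to a space which is finite over $W$, hence over $L$. So $Y'$ extends along $L$. We conclude by Theorem~\ref{thm:criterion} and Lemma~\ref{lem:noether}.
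\end{proof}

We call a finite \'etale morphism \textbf{tame} if it induces tamely ramified extensions of completed residue fields at all rank one points of the associated adic spaces. This is implied by tameness in the sense of \cite{Hub21}, and it is stable under pull-back. The order of the Galois group of a tame cover may be divisible by $p$.

\begin{cor}\label{cor:tame}
In the situation of Theorem~\ref{thm:discs}, if $Y\to X\setminus Z$ is tame, then $Y$ extends to $X$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:discs}, we may assume that we are in Setup~\ref{setup} with $n=1$ and $g=x_1$. By Theorem~\ref{thm:criterion}, it suffices to show that $|\partial^{[j]}f|_t\leq e^{-jt}|f|_t$ for all $f\in\cO(Y_t)$.

Let $F$ be the completion of the fraction field of $\cO(U_t)$ for the multiplicative norm $|\cdot|_t$. Then $\cO(Y_t)\otimes_{\cO(U_t)}F$ is a finite product of fields $E$, and $|f|_t$ is the maximum of the absolute values of $f$ in these fields. Each $E/F$ is tame and $|F^\times|=|K^\times|$ is divisible. So $E/F$ is unramified, which means that $E^\circ$ is finite \'etale over $F^\circ$.

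Choose $c\in K$ with $|c|=e^t$ and consider the homomorphism $f\mapsto\sum_jc^j\partial^{[j]}f\cdot\xi^j$. For $f\in\cO(U_t)$, no coefficient of this series is larger than the constant one. Hence it extends to $F$ and induces a homomorphism $F^\circ\to F^\circ[\![\xi]\!]$. By \'etaleness, the latter lifts to a homomorphism $E^\circ\to E^\circ[\![\xi]\!]$ which is the identity modulo $\xi$. By uniqueness of such lifts for the \'etale $\cO(U_t)$-algebra $\cO(Y_t)$, the induced map $\cO(Y_t)\to E[\![\xi]\!]$ is given by the same formula. The estimate follows.
\end{proof}

\subsection{Algebraicity and examples}\label{ss:RET}

Let $U$ be a separated scheme of finite type over $K$. Analytification preserves normality and connected components \cite[\S2]{Con99}. A morphism between finite \'etale covers is determined by its graph, which is open and closed in their fibre product. So the functor $\FEt_U\to\FEt_{U^\an}$ is fully faithful. We call the objects in its essential image \textbf{algebraic}. If $U$ is proper, then by rigid GAGA \cite{Kop74} analytification is an equivalence between finite schemes over $U$ and finite rigid spaces over $U^\an$.

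\begin{cor}\label{cor:small-boundary}
Let $X$ be a proper, normal and generically smooth $K$-scheme, and let $U\subseteq X$ be an open subscheme whose complement has codimension at least two. Then $\FEt_U\to\FEt_{U^\an}$ is an equivalence.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:purity}, a finite \'etale cover of $U^\an$ extends to a cover of $X^\an$. This is the analytification of a finite $X$-scheme, which is \'etale over $U$ because its analytification is.
\end{proof}

\begin{thm}\label{thm:RET}
Suppose that $K$ is algebraically closed. Let $U$ be a separated scheme of finite type over $K$ and let $Y\to U^\an$ be finite \'etale. Then $Y$ is algebraic if and only if its pull-back to $W^\an$ is algebraic for every morphism $W\to U$ from a smooth curve. In particular, $Y$ is algebraic if it is tame.
\end{thm}

\begin{proof}
The condition is clearly necessary. By Corollary~\ref{cor:tame} and GAGA on the smooth compactification of $W$, it holds for tame covers. It remains to prove that it is sufficient.

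Suppose first that $U$ is normal and connected, of dimension $n\geq1$. A separating transcendence basis gives a dense open $U_0\subseteq U$ and a finite \'etale morphism from $U_0$ to a dense open $U'\subseteq\bP^n$. Let $Y'\to(U')^\an$ be the finite \'etale cover obtained from $Y|_{U_0^\an}$ by composition. The preimage in $U_0$ of a projective line meeting $U'$ is a smooth curve, so the restriction of $Y'$ to such a line is algebraic.

Consider one of the standard polydiscs covering $(\bP^n)^\an$. After a linear change of coordinates, there is a $g$ as in Setup~\ref{setup} with $\{g\neq0\}\subseteq(U')^\an$. Every line of the polydisc in a coordinate direction lies in a projective line meeting $U'$, so $Y'$ extends along it. By Theorem~\ref{thm:criterion} and Lemma~\ref{lem:ff}, the cover $Y'$ extends to a cover $\ov Y$ of $(\bP^n)^\an$.

Let $X$ be the normalisation of $\bP^n$ in $U_0$. By Lemma~\ref{lem:ff}, the map $Y'\to U_0^\an$ extends to a finite morphism $\ov Y\to X^\an$. By GAGA, we get $Y|_{U_0^\an}\simeq Y_0^\an$ for a finite \'etale $Y_0\to U_0$. Let $Y_1$ be the normalisation of $U$ in $Y_0$. The covers $Y_1^\an$ and $Y$ of $U^\an$ agree over $U_0^\an$, and so they are isomorphic by Lemma~\ref{lem:ff}. In particular $Y_1\to U$ is \'etale, and $Y$ is algebraic.

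In general, let $\widetilde U\to U$ be the normalisation of $U_{\mathrm{red}}$. The pull-back of $Y$ to $\widetilde U^\an$ is algebraic by the above, and so is its descent datum, by full faithfulness. Finite surjective morphisms of noetherian schemes are of effective descent for finite \'etale covers \cite[IX, Th\'eor\`eme~4.7]{SGA1}. We thus obtain a finite \'etale $Y_1\to U$ such that $Y_1^\an$ and $Y$ have isomorphic descent data. The same theorem, applied to the algebras of the affinoid opens of $U^\an$, shows that $Y_1^\an\simeq Y$.
\end{proof}

In the following examples, $K$ is algebraically closed.

\begin{ex}[Artin--Schreier covers]\label{ex:AS}
Let $f=\sum_mf_mx^m$ be a function on $\bD\setminus\{0\}$. For $l>0$ prime to $p$, the sum
\[
\sigma_l(f)=\sum_{i\geq0}(f_{-lp^i})^{1/p^i}
\]
converges and is additive in $f$. For $f=u^p-u$ it telescopes to zero. Suppose that the cover $w^p-w=f$ extends to $\bD$. By Lemma~\ref{lem:ff} the action of $\bZ/p\bZ$ extends as well, so the cover comes from a $\bZ/p\bZ$-torsor over $\Spec(K\langle x\rangle[1/x])$. Hence $f$ differs from an element of $K\langle x\rangle[1/x]$ by a function of the form $u^p-u$, and $\sigma_l(f)=0$ for large $l$. This justifies the example at the start of the introduction.
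\end{ex}

\begin{ex}[One family of discs is not enough]
Let $b_i\in K^\times$ be a sequence tending to zero, and consider the cover $Y$ of $\{x_2\neq0\}\subseteq\bD^2$ given by
\[
w^p-w=f,\qquad f=x_1\sum_{i\geq1}(b_i/x_2)^{p^i}.
\]
On the line $x_1=a$, set $v_i=a^{1/p^i}b_i/x_2$. Then $f=\sum_iv_i+u^p-u$ on this line, where $u=\sum_i\sum_{0\leq l<i}v_i^{p^l}$. Since $\sum_iv_i$ has at most a simple pole, $Y$ extends along every line $x_1=a$. On the diagonal $x_1=x_2$, however, we have $\sigma_{p^i-1}(f)=b_i^{p^i}\neq0$ for all $i\geq1$. By Example~\ref{ex:AS}, the cover $Y$ does not extend to $\bD^2$.
\end{ex}

\begin{ex}[Hopf surface]
Let $c\in K$ with $0<|c|<1$, and let $H$ be the quotient of $(\bA^2)^\an\setminus\{0\}$ by the group of scalings $c^\bZ$. A finite \'etale cover of $H$ is a $c^\bZ$-equivariant finite \'etale cover of $(\bA^2)^\an\setminus\{0\}$. By Theorem~\ref{thm:purity}, it extends to an equivariant finite \'etale cover of $(\bA^2)^\an$. The extension splits over a small polydisc $B$ around the origin, hence over every $c^{-m}B$, and hence over the whole plane. So finite \'etale covers of $H$ correspond to finite sets with a permutation, and $\pi_1(H)\simeq\widehat\bZ$.
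\end{ex}

\begin{thebibliography}{SGA1}

\bibitem[AS02]{AS02} A.~Abbes and T.~Saito, \emph{Ramification of local fields with imperfect residue fields}, Amer. J. Math. \textbf{124} (2002), 879--920.

\bibitem[And18]{And18} Y.~Andr\'e, \emph{Le lemme d'Abhyankar perfecto\"ide}, Publ. Math. IH\'ES \textbf{127} (2018), 1--70.

\bibitem[Bar76]{Bar76} W.~Bartenwerfer, \emph{Der erste Riemannsche Hebbarkeitssatz im nichtarchimedischen Fall}, J. Reine Angew. Math. \textbf{286/287} (1976), 144--163.

\bibitem[Ber93]{Ber93} V.~G.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993), 5--161.

\bibitem[Bha18]{Bha18} B.~Bhatt, \emph{On the direct summand conjecture and its derived variant}, Invent. Math. \textbf{212} (2018), 297--317.

\bibitem[BGR84]{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert, \emph{Non-Archimedean analysis}, Grundlehren Math. Wiss. 261, Springer, 1984.

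\bibitem[CD94]{CD94} G.~Christol and B.~Dwork, \emph{Modules diff\'erentiels sur des couronnes}, Ann. Inst. Fourier \textbf{44} (1994), 663--701.

\bibitem[Con99]{Con99} B.~Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier \textbf{49} (1999), 473--541.

\bibitem[Far20]{Far20} L.~Fargues, \emph{Simple connexit\'e des fibres d'une application d'Abel--Jacobi et corps de classes local}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{53} (2020), 89--124.

\bibitem[GR58]{GR58} H.~Grauert and R.~Remmert, \emph{Komplexe R\"aume}, Math. Ann. \textbf{136} (1958), 245--318.

\bibitem[Han20]{Han20} D.~Hansen, \emph{Vanishing and comparison theorems in rigid analytic geometry}, Compos. Math. \textbf{156} (2020), 299--324.

\bibitem[H\"ub21]{Hub21} K.~H\"ubner, \emph{The adic tame site}, Doc. Math. \textbf{26} (2021), 873--945.

\bibitem[Kie67]{Kie67} R.~Kiehl, \emph{Theorem A und Theorem B in der nichtarchimedischen Funktionentheorie}, Invent. Math. \textbf{2} (1967), 256--273.

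\bibitem[K\"op74]{Kop74} U.~K\"opf, \emph{\"Uber eigentliche Familien algebraischer Variet\"aten \"uber affinoiden R\"aumen}, Schr. Math. Inst. Univ. M\"unster (2), Heft 7, 1974.

\bibitem[L\"ut74]{Lut74} W.~L\"utkebohmert, \emph{Der Satz von Remmert--Stein in der nichtarchimedischen Funktionentheorie}, Math. Z. \textbf{139} (1974), 69--84.

\bibitem[L\"ut93]{Lut93} W.~L\"utkebohmert, \emph{Riemann's existence problem for a $p$-adic field}, Invent. Math. \textbf{111} (1993), 309--321.

\bibitem[L\"ut22]{Lut22} W.~L\"utkebohmert, \emph{On extension of rigid analytic objects}, M\"unster J. Math. \textbf{15} (2022).

\bibitem[Ram05]{Ram05} L.~Ramero, \emph{Local monodromy in non-archimedean analytic geometry}, Publ. Math. IH\'ES \textbf{102} (2005), 167--280.

\bibitem[Sch15]{Sch15} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. (2) \textbf{182} (2015), 945--1066.

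\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Siu74]{Siu74} Y.-T.~Siu, \emph{Techniques of extension of analytic objects}, Lecture Notes in Pure and Appl. Math. 8, Marcel Dekker, 1974.

\end{thebibliography}

\end{document}
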